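# A polynomial kernel for vertex planarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether a graph can be made planar by deleting $k$ vertices has a deterministic polynomial kernel. We also prove that every minor-minimal graph that cannot be made planar by deleting $k$ vertices has size polynomial in $k$. The best previous results were an approximate kernel and a doubly exponential bound, respectively.

## 1. Introduction

A set $S\subseteq V(G)$ *planarizes* $G$ if $G-S$ is planar. Let $\mathrm{pl}(G)$ be the least size of such a set. Vertex Planarization asks whether $\mathrm{pl}(G)\le k$. It is the basic case of vertex deletion to a minor-closed class of unbounded treewidth.

**Previous results.**

- *Algorithms.* The problem can be solved in time $2^{O(k\log k)}n$ [8]. Morelle, Sau, Stamoulis and Thilikos [12] solve deletion to any fixed minor-closed class in time $2^{\mathrm{poly}(k)}n^2$. These algorithms give only exponential kernels.
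- *Kernels.* Fomin, Lokshtanov, Misra and Saurabh [5] obtained polynomial kernels when the target class has bounded treewidth. The general case is still listed as a major open problem in [7], and planarization is one of the main open problems in kernelization [6, 9, 10]. The best result for it is the 510-approximate polynomial kernel of Jansen and Włodarczyk [10].
- *Obstructions.* Sau, Stamoulis and Thilikos [16] proved that minor-minimal graphs with $\mathrm{pl}(G)>k$ have at most $2^{2^{\mathrm{poly}(k)}}$ vertices.

**New results.**

**Theorem 1.** *A deterministic polynomial-time algorithm transforms any instance $(G,k)$ of Vertex Planarization into an equivalent instance $(G',k')$ with $k'\le k$ and $|V(G')|\le (k+2)^{O(1)}$.*

**Theorem 2.** *Every minor-minimal graph with $\mathrm{pl}(G)>k$ has $(k+2)^{O(1)}$ vertices.*

Both follow from one statement. Write $\mathrm{pl}_k(G)=\min(\mathrm{pl}(G),k+1)$.

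**Theorem 3.** *Given $G$, $k$ and a planarizing set $X$, one can compute in deterministic polynomial time a topological minor $G'$ of $G$ with $(k+|X|+2)^{O(1)}$ vertices and $\mathrm{pl}_k(G')=\mathrm{pl}_k(G)$.*

*Proof of Theorems 1 and 2.* The first phase of the algorithm of [10] is exact and deterministic (see Section 2 there). In polynomial time it either concludes that $\mathrm{pl}(G)>k$, or returns an equivalent instance with parameter at most $k$ together with a planarizing set of size $k^{O(1)}$. Applying Theorem 3 to that instance proves Theorem 1.

A minor-minimal graph with $\mathrm{pl}(G)>k$ has a planarizing set of size $k+1$, and Theorem 3 must return the graph itself. This proves Theorem 2. ∎

**Method.** Inside a planar part of $G$, an optimal solution is a network of slits in a disk. It differs from a Steiner forest because it may pass through surviving vertices, which we call stitches. We show that every branch node of the network is the centre of a three-legged spider that is embedded with constant distortion (Section 4). A planar graph has only polynomially many such centres (Section 3). The rest of the network consists of shortest paths, and this yields an irrelevant edge (Sections 5 and 6).

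Cutting a plane graph open along a short subgraph is taken from [9, 14]. Sections 5 and 6 also adapt the nested-cycle reductions of [9, 10], the hitting sets and bounded-boundary reductions of [5, 10], and the grid argument of [11].

## 2. Conventions

Input graphs are simple, while auxiliary plane graphs may have parallel edges. Drawings are piecewise linear. The *cycle rank* of a graph is $|E|-|V|$ plus its number of components. The parameter $\mathrm{pl}$ is minor-monotone and unchanged by subdividing edges.

An edge $e$ is *irrelevant in $G$* if $\mathrm{pl}_k(G-e)=\mathrm{pl}_k(G)$. A *piece* $(B,T)$ is a planar graph $B$ with a set $T\subseteq V(B)$ of *terminals*. A *host* of the piece is a graph $G\supseteq B$ in which every edge incident with $V(B)\setminus T$ belongs to $B$. An edge is *irrelevant for the piece* if it is irrelevant in every host.

We use two standard facts.

**Bridges** (see [1]). The bridges of a cycle $C$ in a graph $H$ are its chords and the components of $H-V(C)$ with their edges to $C$. Two bridges *avoid* each other if $C$ can be divided into two closed arcs, each containing the attachments of one bridge. Bridges drawn on the same side of $C$ avoid each other. Conversely, if $H$ is planar and the bridges pairwise avoid each other, then $H$ has a drawing in which $C$ bounds a face.

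**Duality.** Let $H$ be drawn in a closed disk bounded by a cycle of $H$, and let $x,y$ lie on that cycle. If every $x$–$y$ path has an internal node in a set $D$, then some arc across the disk separates $x$ from $y$ and meets $H$ only in $D\setminus\{x,y\}$.

## 3. Taut spiders have few centres

A *spider* in a graph $R$ consists of three nontrivial paths, its *legs*, that share only their first node, its *centre*. It is *$\lambda$-taut* if the distance in the spider between any two of its nodes is at most $\lambda$ times their distance in $R$.

**Lemma 4.** *Fix $\lambda\ge1$. Let $R$ be an $n$-node planar graph, let $T\subseteq V(R)$, and let $\ell\ge2$. In time polynomial in $n$ and $\ell$ one can compute a set of $|T|^3\ell^{O(1)}\log n$ nodes that contains the centre of every $\lambda$-taut spider whose legs have length at most $\ell$ and end in $T$.*

*Proof.* We use the sparse covers of Busch, LaFortune and Tirthapura [3]. For each $\gamma\ge 1$, one can compute in polynomial time clusters of radius less than $16\gamma$ such that every ball of radius $\gamma$ lies in a cluster and every node lies in at most 18 clusters. Assign each node to a cluster containing its $\gamma$-ball. Every $\gamma$-ball meets at most 18 parts of the resulting partition.

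For $0\le j\le\lceil\log_2\ell\rceil$, let $\mathcal P_j$ be this partition for $\gamma=2^{j-5}$, using singletons when $j<5$. The parts of $\mathcal P_j$ have diameter less than $2^j$ in $R$. A path of length at most $2^j$ meets $O(1)$ of them.

A *labelling* gives each part at each level a label in $\{0,1,2,3\}$. It induces a colouring of the nodes: a node receives the label of the highest-level part that contains it and has a nonzero label, or colour 0 if there is no such part.

Fix a spider as in the statement, with centre $p$ and legs $L_1,L_2,L_3$. Call a part of $\mathcal P_j$ *relevant* if it contains a spider node at distance less than $2\lambda2^j$ from $p$ along the spider. There are $O(\log \ell)$ relevant parts in total. The *correct* label of a relevant part is $i$ if its intersection with the spider lies in $L_i-p$, and 0 if there is no such $i$.

Suppose all relevant parts are labelled correctly. Then $p$ has colour 0. Let $v\in L_i-p$ be at distance $s$ from $p$ along the leg, and let $j$ be least with $s<2\lambda2^j$. The parts containing $v$ at levels $j$ and above are relevant, so their labels are 0 or $i$. The part at level $j$ has label $i$. Indeed, either $j=0$ and it is a singleton, or $s\ge\lambda2^j$ and tautness puts $v$ at distance at least $2^j$ from the other legs. Hence all of $L_i-p$ has colour $i$.

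Naor, Schulman and Srinivasan [13] construct, in time $2^{O(d)}m^{O(1)}$, a family of $2^{O(d)}\log m$ binary strings of length $m$ that realizes every pattern on every $d$ positions. With two bits per label, this gives $\ell^{O(1)}\log n$ labellings, and every spider is labelled correctly by one of them.

For each labelling and each triple $a_1,a_2,a_3\in T$ with colours $1,2,3$, output the nodes of colour 0 that are adjacent to the monochromatic components of all three $a_i$. There are at most two such nodes, because $R$ has no $K_{3,3}$ minor. Every centre is output. ∎

## 4. Optimal solutions in a disk

A *disk piece* is a piece $(B,T)$ together with a connected bipartite graph $R$ drawn in a closed disk $\Delta$, such that:

- $\partial\Delta$ is a cycle of $R$, and every face of $R$ in $\Delta$ is bounded by a closed walk of length four;
- one colour class of $R$ is $V(B)$, and the other consists of *face nodes*;
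- the edges of $B$ are drawn one in each face of $R$, joining its two corners in $V(B)$;
- $T=V(B)\cap\partial\Delta$.

Thus $R$ is the vertex–face incidence graph of $B$. We say *node* for a member of $V(R)$ and reserve *vertex* for members of $V(B)$. Let $t$ be the length of $\partial\Delta$, and let $n=|V(R)|$.

**Proposition 5.** *Given a disk piece and $k$, one can compute in polynomial time a set $Z$ of $(t+k)^{O(1)}\log n$ nodes, each on $\partial\Delta$ or of degree at least three, with the following property. If $S$ is a minimum planarizing set of a host and $|S|\le k+1$, then every vertex of $(S\cap V(B))\setminus Z$ lies on a shortest path of $R$ that joins two nodes of $Z$ and has length at most $2k+6$.*

For the proof, fix a host $G$ and such a set $S$. After deleting $S\setminus V(B)$ from $G$, we may assume $S\subseteq V(B)$. Let $K$ be $G$ without the edges and non-terminal vertices of $B$.

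### 4.1 Networks

A *network* is a subgraph $N$ of $R$ containing $\partial\Delta$, together with a set $D\subseteq V(N)\cap V(B)$ of *stitches*. The other vertices of $B$ in $N$ are *deleted*, and their number is the *cost*. The *space* of the network is
$$Y=(K-\text{deleted vertices})\ \cup\ (\Delta\setminus N)\ \cup\ D ,$$
where $K$ is an abstract 1-complex that meets $\Delta$ only at the terminals. The network is *feasible* if every finite graph drawn in $Y$ is planar.

We note three facts.

1. Every feasible network has cost at least $|S|$, since $G$ minus the deleted vertices is drawn in $Y$.
2. The network $N=R$, $D=V(B)\setminus S$ is feasible. In each face of $R$, a graph drawn in $Y$ is plane and meets the rest only at undeleted ends of the edge of $B$ in that face. It can therefore be drawn along a plane drawing of $G-S$.
3. Turning a stitch into a deleted vertex only shrinks $Y$, and so does adding nodes and edges of $R$ to $N$. Both operations preserve feasibility.

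A *slit* is a component of $N-D$. It is *outer* if it meets $\partial\Delta$, and *inner* otherwise. Stitches are pairwise nonadjacent. A *branch node* is a node outside $\partial\Delta$ of degree at least three in $N$. A path of $N$ is *bare* if it has no edge on $\partial\Delta$ and its internal nodes have degree two in $N$.

**Lemma 6.** *Each of the following operations preserves feasibility.*

*(a) Remove a node of degree at most one.*

*(b) Remove the edges and internal nodes of a bare path $\sigma$ with at most one internal stitch, provided another path $\sigma'$ of $N$ with the same ends has at most as many internal stitches.*

*(c) Remove everything strictly inside a cycle with exactly two stitches, provided the two remaining arcs of the cycle lie in different slits.*

*Proof.* Let $M$ be a finite graph drawn in the new space.

(a) Push $M$ off the removed node and its edge.

(b) Let $\Omega$ be the disk bounded by $\sigma\cup\sigma'$. If $N\cap\Omega$ contains a path other than $\sigma$ between the two ends with no internal stitch, use it as $\sigma'$ and shrink $\Omega$ accordingly. Otherwise $\sigma$ and $\sigma'$ each have exactly one internal stitch, say $u$ and $u'$. In that case duality gives an arc in $Y$ across $\Omega$ from $u'$ to $u$.

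Let $\Lambda$ be a thin lens along $\sigma$ on the side away from $\Omega$, with interior disjoint from $N$. Squeeze $\Omega\cup\Lambda$ homeomorphically onto $\Lambda$, fixing the far side of $\Lambda$ and sending $\sigma'$ to $\sigma$. If $u'$ exists, send it to $u$. Apply this map to the part of $M$ in $\Omega\cup\Lambda$. If $M$ uses $u'$, this splits it into two vertices $u'$ and $u$, which we join by the arc. The result is drawn in $Y$ and has $M$ as a minor.

(c) Let $x,y$ be the two stitches. By duality, $Y$ contains an $x$–$y$ arc inside the cycle. Replacing the part of $M$ inside the cycle by this arc gives a planar graph. The replaced part is drawn in a disk and attaches only at $x$ and $y$, so it can be reinserted along the arc. ∎

### 4.2 Minimal networks

Choose an inclusion-minimal $N$ that is feasible with $D=(V(N)\cap V(B))\setminus S$. By fact 1, $N$ contains $S$ and has minimum cost. If no terminal is a stitch, then $N=\partial\Delta$ and there is nothing to prove. So assume that some terminal is a stitch.

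**Lemma 7.** *(i) $N$ has minimum degree at least two, and every slit is a tree. A cycle with exactly one stitch uses two boundary edges at that stitch.*

*(ii) Two slits have at most two common adjacent stitches. Two stitches have at most two common adjacent slits.*

*Proof.* Part (i) follows from Lemma 6(a), and from Lemma 6(b) applied to a single edge. If (ii) fails, then $N$ contains three internally disjoint paths between two nodes, any two of which form a cycle as in Lemma 6(c). One of the paths lies inside the cycle formed by the other two, contradicting minimality. ∎

In particular, the edges at a non-terminal stitch go to distinct slits. An inner slit has at least two edges leaving it, and they go to distinct stitches.

An *exit* of an inner slit $g$ is a set of one of two kinds:

- $\{u\}$, where $u$ is a terminal stitch adjacent to $g$;
- $\{u,b\}$, where $u$ is a non-terminal stitch adjacent to both $g$ and the outer slit $b$.

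A set of stitches and slits *blocks* $g$ if it meets every exit of $g$.

**Lemma 8.** *A set of size at most two that blocks an inner slit $g$ consists of two stitches adjacent to $g$.*

*Proof.* Otherwise there are an outer slit $y$ and a stitch or slit $x$ such that every exit contains $x$ or $y$. We show that removing $g$ preserves feasibility, contradicting minimality.

Let $\Omega$ be a thin closed disk around $g$ and its incident edges. Choose its boundary $C$ to pass through the stitches adjacent to $g$ and otherwise avoid $N$. Then $C\subseteq Y$, and the new space is $Y\cup\Omega$. An *attachment* of a subset of $Y\setminus\Omega$ is a point of $C$ at which an arc in that subset ends.

It suffices to show that the components of $Y\setminus\Omega$ pairwise avoid each other. Indeed, given a graph $M$ in $Y\cup\Omega$, take $(M\setminus\Omega)\cup C$ and add arcs until distinct bridges of $C$ lie in distinct components. This graph is drawn in $Y$, so it is planar, and it then has a drawing in which $C$ bounds a face. Insert $M\cap\Omega$ into that face.

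Call the components of $(Y\cap\Delta)\setminus\Omega$ *parts*, and call a part *anchored* if it contains a terminal. An unanchored part is itself a component of $Y\setminus\Omega$, and it avoids every other component. To see this, replace $K$ by one vertex outside $\Delta$ joined to all terminal stitches. This merges the components other than the unanchored parts, loses none of their attachments, and draws everything in the plane outside $C$.

The remaining components consist of anchored parts and portions of $K$. The only terminal that can lie on $C$ is $x$. So each of their attachments other than $x$ belongs to an anchored part. Let $q$ be the number of anchored parts with an attachment other than $x$. If $q\le1$, we are done.

Otherwise take, in each of these $q$ parts, an arc from such an attachment to $\partial\Delta$. The arcs divide $\Delta\setminus\Omega$ into $q$ sectors. Every closed sector contains an exit. If not, we could walk from one of its bounding arcs to the other without leaving $Y\setminus\Omega$: follow $\partial\Delta$, going closely around each outer slit and through its adjacent stitches.

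A slit lies in only one sector. So does $x$ if it is a stitch on $C$, since no arc starts there. Every exit contains $x$ or $y$, so $q=2$ and one of the two chosen exits contains $x$.

These two exits give paths from stitches $u,u'\in C$ to $\partial\Delta$ that meet $Y$ only in $u$ and $u'$. The attachments of the two parts therefore lie on the two closed arcs of $C$ between $u$ and $u'$, one arc being a point if $u=u'$. If $x$ is a stitch, then $x\in\{u,u'\}$. Thus at most two remaining components have an attachment other than $x$, and if there are two, they avoid each other. ∎

**Lemma 9.** *A set $\mathcal A$ of $c$ stitches and slits blocks $O(c^6)$ inner slits.*

*Proof.* Enlarge $\mathcal A$ to $\mathcal A'$ by adding every stitch adjacent to two slits of $\mathcal A$. By Lemma 7, $|\mathcal A'|=O(c^2)$.

Let $g\notin\mathcal A$ be blocked. From each exit of $g$, pick its stitch if that is in $\mathcal A'$, and its slit otherwise. By Lemma 8, the picked set consists of two stitches or has at least three members. Each pair of stitches accounts for at most two slits $g$, by Lemma 7.

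For the other case, contract every slit to a node. Also contract each stitch outside $\mathcal A'$ that is adjacent to a slit of $\mathcal A$ into that unique slit. Now $g$ is adjacent to all members of its picked set. The graph is planar, so each triple of $\mathcal A'$ accounts for at most two slits $g$. ∎

**Lemma 10.** *Every branch node $p$ has three paths in $N$ to $\partial\Delta$ that are disjoint apart from $p$ and contain $O(1)$ stitches.*

*Proof.* We first find three paths without the bound on stitches. Suppose that a set $A$ of at most two nodes other than $p$ meets all paths from $p$ to $\partial\Delta$. Let $Q$ be the component of $N-A$ containing $p$.

Suppose $Q$ contains a whole slit. That slit is inner, and it is blocked by the stitches or slits containing the nodes of $A$. By Lemma 8, $A$ consists of two stitches. Hence every slit meeting $Q$ lies in $Q$ and is adjacent to both of them. A stitch in $Q$ would give two slits with three common stitches. So $Q$ is a single slit with exactly two edges leaving it. By Lemma 7(i) all its nodes have degree two, a contradiction.

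Otherwise every slit meeting $Q$ also meets $A$. If $Q$ contains a stitch, then $A$ consists of nodes of two different slits, and the stitch has degree two and joins these slits. There is at most one such stitch, by Lemma 6(b). If $Q$ contains no stitch, then $A$ contains at most one. In either case, the edges incident with $Q$ form a graph with at most one stitch and no boundary edge. By Lemma 7(i), this graph is a tree whose leaves lie in $A$. It is thus a path, again a contradiction.

Menger's theorem now gives three paths from $p$. Stop each one when it first reaches $\partial\Delta$ or has met $L$ distinct slits, where $L$ is a large absolute constant. By Lemma 7, the stopped paths have $O(1)$ stitches.

For each inner slit they meet, choose at most seven exits such that any pair missed by some exit is missed by a chosen one. To do so, choose one exit. For each of its members, choose an exit missing that member. For each member of this second exit, choose an exit missing both members. Skip any choice that is impossible.

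Let $N_0$ be induced by all slits and stitches that meet the stopped paths or belong to chosen exits. It has $O(1)$ stitches. Any set $A$ of at most two nodes other than $p$ misses one stopped path. If that path does not reach $\partial\Delta$, then by Lemma 9 one of its $L$ slits avoids $A$ and is either outer or has a chosen exit containing no node of $A$. So $N_0-A$ has a path from $p$ to $\partial\Delta$. Apply Menger's theorem in $N_0$. ∎

**Lemma 11.** *For every $c$ there is an $h$ with the following property. Let $\tau\subseteq N$ be a tree with at most $c$ leaves and at most $c$ stitches. Let $Q$ be a subpath of $\tau$ whose internal nodes have degree two in $\tau$ and include at least $h$ branch nodes. Then some path of $N$ with at most two stitches leads from one of these branch nodes to $\partial\Delta$ and is otherwise disjoint from $\tau$.*

*Proof.* If $h$ is large, many of the branch nodes lie on one stitch-free subpath of $Q$, inside a slit $s$. From each of them, leave by an edge outside $\tau$ and continue through $s$ until reaching a stitch or $\partial\Delta$. By Lemma 7(i), these paths are pairwise disjoint, and each stitch of $\tau$ and each component of $\tau-D$ is met again by at most one of them. So many of the paths meet $\tau$ only at their start.

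If one of those reaches $\partial\Delta$, we are done. Otherwise they end at distinct non-terminal stitches $u_j$, each adjacent to a slit $g_j\ne s$. By Lemma 7(ii), each slit occurs at most twice among the $g_j$. By Lemma 9, some $g_j$ is disjoint from $\tau$ and is either outer or has an exit avoiding all slits and stitches that meet $\tau$. Continue through $g_j$, and through that exit if needed. ∎

### 4.3 Using optimality

**Lemma 12.** *There is an absolute constant $\lambda$ such that every branch node $p$ is the centre of a $\lambda$-taut spider in $R$ whose legs end on $\partial\Delta$.*

*Proof.* **Construction.** Start with the three paths of Lemma 10, each stopped at its first boundary node, and call them *active*. We grow a tree whose leaves are exactly its nodes on $\partial\Delta$. Let $h$ be given by Lemma 11 for a sufficiently large absolute constant $c$.

If an active path $Q$ has at least $2h$ internal branch nodes, *advance* it as follows. Use Lemma 11 to add a path $H_1$ to $\partial\Delta$ from a node $q_1$ among its first $h$ internal branch nodes. Then add a path $H_2$ from a node $q_2$ among the next $h$.

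There are now three leaves beyond $q_1$, and the end of $H_1$ is the first or last of them along $\partial\Delta$. Let $W$ be the tree path between the first and last of these leaves, and call $W$ a *crosscut*. It contains $q_1$ and $q_2$. The new active path runs from $q_2$ to the middle leaf, and $W$ separates it from the rest of the tree.

We must specify the tree $\tau$ in Lemma 11. First advance each initial path once, if possible, with $\tau$ the whole current tree. In later steps, let $\tau$ consist of the active path, its last crosscut, and $H_1$ once it is found. New paths avoid that crosscut, so they miss the rest of the tree. Every active path is a subpath of an initial path or of a path from Lemma 11. Hence the numbers of leaves and stitches of $\tau$ are bounded independently of $h$.

Continue until no active path can be advanced. Let $\Sigma$ be the spider joining $p$ to the ends of the final active paths. By construction:

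- the crosscuts are pairwise disjoint, and each has $O(1)$ stitches;
- each crosscut meets $\Sigma$ in a subpath of one leg, and separates the two remaining parts of $\Sigma$ in $\Delta$;
- a subpath of $\Sigma$ that meets $j$ crosscuts has $O(j+1)$ branch nodes and stitches.

**Tautness.** Let $x,y$ be distinct nodes of $\Sigma$. Let $\pi$ be the path between them in $\Sigma$, and let $\gamma$ be a shortest $x$–$y$ path in $R$, of length $d$. Let $W_1,\dots,W_j$ be the crosscuts meeting $\pi$. Each contains $x$ or $y$ or separates them, so it meets $\gamma$. Therefore $j\le d+1$.

Take a minimal subpath $W_i'$ of $W_i$ from $\gamma$ to $\pi$. The ends of these subpaths on $\pi$ divide $\pi$ into at most $j+1$ portions. Each portion meets at most two crosscuts, so it has $O(1)$ branch nodes and stitches. In each portion choose a longest subpath $\sigma_i$ with no internal branch node or stitch. These paths are bare, and $|\pi|=O(\sum_i|\sigma_i|)$.

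Add $\gamma$ to $N$, and make every vertex on $\gamma\cup\pi\cup\bigcup_i W_i'$ deleted. This costs $O(d)$. Let $U$ consist of $\gamma$, the paths $W_i'$, and what remains of $\pi$ after removing the edges and internal nodes of the $\sigma_i$. The graph $U$ is connected and has no stitches.

Split each $\sigma_i$ at its nodes on $\gamma$. Every resulting subpath that is not an edge of $\gamma$ is bare, has both ends in $U$, and has no edge in $U$. By Lemma 6(b), we can remove all these subpaths. This saves at least $\sum_i(|\sigma_i|/2-1)-(d+1)$. Our network had minimum cost, so $\sum_i|\sigma_i|=O(d)$. Hence $|\pi|=O(d)$. ∎

*Proof of Proposition 5.* By Lemma 10, every branch node is within distance $O(k+1)$ of $\partial\Delta$. The legs in Lemma 12 therefore have length $O(k+t)$. Apply Lemma 4 with the boundary nodes as possible ends, discard output nodes of degree less than three, and add the boundary nodes. The resulting set $Z$ does not depend on the host, and it contains every branch node of $N$.

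Let $v\in S\setminus Z$. Follow $N$ from $v$ in both directions through non-boundary nodes of degree two. Suppose this closes up into a cycle. By Lemma 7 the cycle has at least two stitches, so it contains a whole inner slit that is blocked by a set of size at most one. This contradicts Lemma 8.

Thus $v$ is internal to a bare path $\sigma$ with both ends in $Z$. Two consecutive internal stitches of $\sigma$ would enclose an inner slit blocked by at most two outer slits. So $\sigma$ has at most one internal stitch, and its length is at most $2k+6$.

Suppose $\sigma$ is not a shortest path. Then some path $\gamma$ of $R$ meets $\sigma$ only at its two ends and is shorter than the subpath $\sigma_0$ between them. Let $\gamma$ and $\sigma_0$ have $m'$ and $m$ internal vertices, respectively. Since $R$ is bipartite, $m'<m$.

Moving the internal stitch of $\sigma$, if there is one, to another internal vertex gives a homeomorphic space at the same cost. Since $v$ is deleted, we may therefore assume that $\sigma_0$ has a deleted internal vertex. Let $s\in\{0,1\}$ be its number of internal stitches, so $m>s$.

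Add $\gamma$ to $N$, leaving at most $s$ internal stitches on it. This costs at most $\max(0,m'-s)$. Now remove $\sigma_0$ by Lemma 6(b), which saves $m-s$. The cost has decreased, a contradiction. ∎

## 5. Irrelevant edges in pieces

**Lemma 13.** *There is a constant $c_0$ such that, in a disk piece with more than $((t+k)\log n)^{c_0}$ face nodes, an irrelevant edge can be found in polynomial time.*

*Proof.* Subdivide each edge $e$ of $B$ by a vertex $m_e$, and join $m_e$ in $R$ to the two face-node corners of its face. This is again a disk piece. Compute $Z$ for it by Proposition 5. No $m_e$ belongs to $Z$.

Call a shortest path of length at most $2k+6$ between two nodes of $Z$ a *$Z$-geodesic*. Mark $e$ if $m_e$ lies on a $Z$-geodesic.

If $e$ is not irrelevant, some host $G$ has $\mathrm{pl}(G-e)\le k$ and $\mathrm{pl}(G-e)<\mathrm{pl}(G)$. A minimum planarizing set of $G-e$, together with $m_e$, is then a minimum planarizing set of the subdivided host. So $e$ is marked. It remains to bound the number of face nodes when every edge is marked.

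Let $f\notin Z$ be a face node. It is adjacent to some $m_e$, so it is internal to a $Z$-geodesic, starting at $x$ say. Any subdivision vertex on this geodesic can be replaced by an end of its edge. Put $\alpha=\mathrm{dist}(x,\cdot)$ and $i=\alpha(f)$. The original vertices around $f$ take both values $i-1$ and $i+1$. So some edge $e=uv$ around $f$ has $\alpha(u)=i-1$ and $\alpha(v)=i+1$. Both neighbours of $m_e$ in $R$ then have $\alpha=i$.

Since $e$ is marked, a $Z$-geodesic from some $x'$ to some $y'$ passes through $f_1,m_e,f_2$ in this order. Put $\beta=\mathrm{dist}(x',\cdot)$ and $j=\beta(m_e)$. Then $\beta(u)=j$. Consider the three disjoint node sets
$$U_1=\{i-\alpha>|\beta-j|\},\qquad U_2=\{j-\beta>|\alpha-i|\},\qquad U_3=\{\beta-j>|\alpha-i|\}.$$
None contains $m_e$. Both $\alpha$ and $\beta$ change by one along each edge of $R$. Hence a shortest $u$–$x$ path lies in $U_1$, the geodesic from $f_1$ to $x'$ lies in $U_2$, and the geodesic from $f_2$ to $y'$ lies in $U_3$.

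The union of $R$ and the subdivided $B$ is planar, and in it $m_e$ is adjacent to $u$, $f_1$ and $f_2$. Three edges $e$ with the same tuple $(x,x',y',i,j)$ would therefore give a $K_{3,3}$ minor. Each edge serves at most two face nodes, so there are at most $|Z|+4|Z|^3(2k+7)^2$ face nodes. ∎

To cut a general piece into disk pieces, we must first shorten long sequences of nested cycles.

**Lemma 14.** *There is a constant $c_1$ such that, in a piece with at most five terminals and cycle rank greater than $c_1$, an irrelevant edge can be found in polynomial time.*

*Proof.* Consider rooted minors, in which the labelled terminals are neither deleted nor identified. The *folio* of a piece is its set of rooted minors with at most 11 vertices. A $K_5$ or $K_{3,3}$ minor of a host survives replacing the piece by a suitable member of its folio. So pieces with the same folio are interchangeable as regards planarity.

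A minimum planarizing set of a host has at most five vertices in $B$, since they could be replaced by $T$. Define the *type* of the piece as the set of triples $(S\cap T,\ |S|,\ \text{folio of }B-S)$ over all $S\subseteq V(B)$ with $|S|\le5$. There are finitely many types, and replacing a piece by one of the same type preserves $\mathrm{pl}$.

By Robertson and Seymour [15], graphs with a fixed set of roots are well-quasi-ordered under rooted minors, and a fixed rooted minor can be found in polynomial time. So each type has finitely many minor-minimal members. Store these in a fixed table, and let $c_1$ bound their cycle ranks.

Compute the type of $B$, and find a minimal model in $B$ of a table entry of that type. The model has cycle rank at most $c_1$, so it misses some edge. That edge is irrelevant by minor-monotonicity. ∎

Let $B$ be drawn on the sphere. A *nest* is a sequence of cycles $C_1,\dots,C_m$ that bound nested closed disks and pairwise intersect in the same set $A$, where $|A|\le1$. It is *clean* if the closed region between $C_1$ and $C_m$ contains no terminal outside $A$.

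**Lemma 15.** *There is a constant $c_2$ such that, given a clean nest of length at least $c_2(k+1)$, an irrelevant edge can be found in polynomial time.*

*Proof.* Put $Q_i=C_i-A$, and let $B_{i,j}$ be the subgraph drawn between $C_i$ and $C_j$, inclusive. Call $B_{i-1,i+1}$ the *collar* at $i$. It is *thick* if $B_{i-1,i+1}-A$ contains three disjoint $Q_{i-1}$–$Q_{i+1}$ paths. Otherwise at most two vertices meet all such paths.

Suppose two collars that are not thick have indices more than $c_1+3$ apart. Their separators and $A$ cut out a piece with at most five terminals that contains more than $c_1$ of the cycles. Lemma 14 applies. So, after passing to a long run of the nest, we may assume that all collars are thick.

Let $H$ be a planar subgraph of a host. We need two observations.

**(A)** *If $H$ contains the collar at $i$, then $H-V(C_i)$ has no $Q_{i-1}$–$Q_{i+1}$ path.* A minimal such path is internally disjoint from the collar. Take three disjoint paths across the collar. Their interiors are joined pairwise by three subpaths of $C_i$, one between each two consecutive paths. Together with $Q_{i-1}$ and $Q_{i+1}$, this gives a $K_5$ minor.

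**(B)** *Suppose $H$ contains $B_{i-1,i}$, and the vertices of $B_{i-1,i}-V(C_{i-1})$ have no other edges in $H$. Then $H$ has a drawing in which $C_i$ bounds a face.* Indeed, apart from bridges attached only within $A$, the bridges of $C_i$ in $H$ have the same attachment sets as those in $B_{i-1,i}$. So they pairwise avoid each other. The symmetric statement holds for $B_{i,i+1}$.

Choose indices $a<c<b$, with at least $k+1$ indices strictly between $a$ and $c$ and between $c$ and $b$. Leave room for $k+1$ collars, disjoint outside $A$, both before $C_a$ and after $C_b$. Let $\mathcal L$ be a maximum family of disjoint $Q_a$–$Q_b$ paths in $B_{a,b}-A$. Choose an edge $e$ of $C_c$ that is on none of these paths, and is incident with $A$ if $A\ne\emptyset$. We claim that $e$ is irrelevant.

Let $G$ be a host, and let $S$ planarize $G-e$ with $|S|\le k$. If $S$ meets $A$, then $S$ planarizes $G$. Otherwise choose collars that avoid $S$, at an index $i$ before $C_a$ and an index $j$ after $C_b$. Let $O$ be $G-S$ without the vertices and edges drawn strictly between $C_i$ and $C_j$. Then $O$ is planar.

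*Case 1: $Q_i$ and $Q_j$ lie in different components of $O-A$.* Split $O$ into two subgraphs that share only $A$, one containing $C_i$ and the other $C_j$. By (B), they can be drawn in the faces of $B_{i,j}$ bounded by these cycles. Hence $G-S$ is planar.

*Case 2: they lie in the same component.* Then $Q_{i-1}$ is joined to $Q_j$ in $O-V(C_i)$. By (A), the set $S_0=S\cap V(B_{i,j})$ separates $Q_i$ from $Q_j$ in $B_{i,j}-A-e$. We find a set $S^*$ with $|S^*|\le|S_0|$ that avoids $C_i\cup C_j$ and separates $Q_i$ from $Q_j$ in $B_{i,j}-A$.

If $|S_0|\ge|\mathcal L|$, take a minimum $Q_a$–$Q_b$ separator in $B_{a,b}-A$. Otherwise take $S^*=S_0$. In that case $S$ misses a path of $\mathcal L$, and it misses some $Q_{a'}$ and $Q_{b'}$ with $a<a'<c<b'<b$. Any $Q_i$–$Q_j$ path in $B_{i,j}-A-S_0$ could be rerouted along these to avoid $e$, so there is no such path.

Now $B_{i,j}-S^*$ splits into two plane graphs that share only $A$, in which $C_i$ and $C_j$ respectively bound faces. By (B), they can be pasted into $O$ one after the other. So $(S\setminus S_0)\cup S^*$ planarizes $G$. ∎

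**Proposition 16.** *Given an $n$-vertex piece $(B,T)$ and $k$, one can compute in polynomial time a spanning subgraph $B'$ whose cycle rank and maximum degree are $((|T|+k+2)\log n)^{O(1)}$, such that every edge of $B$ outside $B'$ is irrelevant for $(B,T)$.*

*Proof.* It suffices to find an irrelevant edge whenever the cycle rank exceeds such a bound. We then repeatedly delete irrelevant edges, including edges at non-terminals of degree one. In every host this preserves $\mathrm{pl}_k$, so by monotonicity each deleted edge is irrelevant for the original piece. The final graph has maximum degree at most $|T|$ plus twice its cycle rank.

Edges in a component without terminals are irrelevant. We may therefore assume that $B$ is connected, has an edge, and has a terminal. Draw $B$ on the sphere. Let $R$ be its vertex–face incidence graph, with one edge for each corner.

Let $A\subseteq V(B)$ with $|A|\le1$. All face nodes lie in one component of $R-A$, since every edge of $B$ has an end outside $A$. Suppose that two face nodes $f,f'$ have distance at least $2m$ in $R-A$.

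For $1\le i\le m$, consider the edges of $B$ that separate a face at distance at most $2i-2$ from $f$ from a more distant face. They form a cut in the dual, so they contain a cycle separating $f$ from $f'$. The vertices of this cycle lie in $A$ or at distance exactly $2i-1$ from $f$. These $m$ cycles are thus disjoint outside $A$, and so they are nested.

Along the nested sequence, each vertex of $T\cup A$ changes between being outside, on, and inside the cycles at most twice. So the sequence contains a clean nest of length $\Omega(m/|T|)$. By Lemma 15, we may assume that, for every such $A$, any two face nodes have distance $O((k+1)|T|)$ in $R-A$.

Let $\Gamma_0$ be a tree of shortest paths in $R$ from one face node to all terminals. For every vertex $v$ of $B$ in $\Gamma_0$ and every two neighbours of $v$ in $\Gamma_0$, add a shortest path between these neighbours in $R-v$. The resulting connected graph $\Gamma$ has size polynomial in $|T|+k$.

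No vertex $w$ of $B$ is a cut node of $\Gamma$. Indeed, every other node reaches $\Gamma_0-w$ without using $w$, and if $w\in\Gamma_0$, the paths added for $w$ reconnect $\Gamma_0-w$.

Consequently no vertex of $B$ occurs twice on a facial walk of $\Gamma$. Each face of $\Gamma$, cut open along its boundary walk, is therefore a disk piece, and every host of $(B,T)$ is a host of it. If $B$ has sufficiently many faces, Lemma 13 applies to one of these disk pieces. ∎

## 6. Proof of Theorem 3

Let $n=|V(G)|$. Call a quantity *small* if it is bounded by a fixed polynomial in $(k+|X|+2)\log n$. We show how to find an irrelevant edge of $G$ unless its cycle rank is small.

**Step 1: treewidth.** Given a planar graph and $r$, one can find in polynomial time either an $r\times r$ grid minor or a tree decomposition of width $O(r)$ [4, Chapter 7]. Suppose a component $P$ of $G-X$ has such a grid minor, for a suitable $r=O((k+1)^2(|X|+1))$. Extend the branch sets so that they partition $V(P)$.

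Place $(2k+3)|X|+1$ square blocks along the diagonal of the grid, each containing $c_2(k+1)$ concentric cycles. Separate them from each other and from the border by more than $k$ rows and more than $k$ columns. If the branch sets of some block contain no neighbour of $X$, its cycles lift to a clean nest in the piece $(P,N(X)\cap V(P))$, and Lemma 15 applies.

Otherwise some $x\in X$ has edges to $2k+3$ blocks. Choose one such edge per block, and let $e$ be one of them. Let $S$ planarize $G-e$ with $|S|\le k$. The set $S$ meets at most $k$ rows and $k$ columns. So two of the other chosen edges end at crossings of rows and columns that $S$ misses.

The missed rows and columns contain a subdivided grid in which these two crossings are interior and share no face. A path between them through $x$ would make this grid nonplanar. Hence $x\in S$, and $e$ is irrelevant.

We may now assume that we have a tree decomposition of $G-X$ of small width $w$.

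**Step 2: planar neighbourhoods.** Given a small set $U\supseteq X$, we construct a small set $U^+\supseteq U$ with the following property.

> (∗) Let $S$ planarize $G$ with $|S|\le k+1$, and let $C$ be a component of $G-U^+$. Then $A=(N(C)\cap U)\setminus S$ has at most two vertices, and $G[C\cup A]$ is planar.

For $A\subseteq U$ with $|A|\le3$, define a family of connected vertex sets $O$ of $G-U$. If $|A|=3$, take those adjacent to every vertex of $A$. If $|A|\le2$, take those for which $G[O\cup A]$ is nonplanar.

Repeatedly choose a lowest node of the tree decomposition whose subtree still contains a member of the family, record its bag, and discard the vertices in that subtree. This takes polynomial time, because the family is closed under connected supersets. It yields either $k+4$ disjoint members or a set of at most $(k+3)(w+1)$ vertices meeting all members.

In the first case, every planarizing set of size at most $k+1$ meets $A$. In the second case, add the hitting set to $U^+$. Doing this for all $A$ gives (∗).

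Put $X_{-1}=\emptyset$, $X_0=X$, and $X_{i+1}=X_i^+$ for $i=0,1,2$. Property (∗) also holds with $X_{-1},X_0$ in place of $U,U^+$. For a component $C$ of $G-X_3$ and a set $A\subseteq X_2$, put
$$B_{C,A}=G[C\cup A\cup(N(C)\setminus X_2)].$$

*Claim. If $S$ planarizes $G$, $|S|\le k+1$, and $A=(N(C)\cap X_2)\setminus S$, then $|A|\le2$ and $B_{C,A}$ is planar.*

The bound on $|A|$ follows from (∗). Hence $A$ misses one of the three layers $X_i\setminus X_{i-1}$ with $0\le i\le2$. Let $C'$ be the component of $G-X_i$ containing $C$. Every vertex of $B_{C,A}$ lies in $C'$ or in $(N(C')\cap X_{i-1})\setminus S$. The claim follows from (∗).

**Step 3: the number of components.** Put $M=2|X_3|+k+3$. For every $A\subseteq X_3$ with $|A|\le3$, mark $M$ components of $G-X_3$ that are adjacent to all of $A$, or all such components if there are fewer.

For $|A|\le2$, call such a component $C$ *bad for $A$* if $G[C\cup A]$ is nonplanar after making $A$ a clique. Mark up to $M$ components that are bad for $A$ as well.

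Let $C$ be unmarked. Let $S$ planarize $G-C$ with $|S|\le k$, and put $A=N(C)\setminus S$. We show that $S$ planarizes $G$.

If $|A|\ge3$, three marked components avoiding $S$ give a $K_{3,3}$ minor of $G-C-S$. If $C$ is bad for $A$, two marked bad components avoiding $S$ give a nonplanar minor. So $|A|\le2$ and $C$ is not bad for $A$. This settles the case $|A|\le1$.

Let $A=\{x,y\}$. At least $2|X_3|+3$ marked components adjacent to $x$ and $y$ avoid $S$. By Euler's formula, at most $2|X_3|$ of them have three neighbours outside $S$. So two of them attach only to $x$ and $y$ in $G-C-S$. Thus $G-C-S$ has a separation at $\{x,y\}$ with an $x$–$y$ path on each side, and it stays planar when $xy$ is added. We can draw $C$ along that edge.

Every edge incident with an unmarked component is therefore irrelevant. We may assume that only a small number of components of $G-X_3$ are incident with edges.

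**Step 4: degrees in $X$.** Consider each of these components $C$ and each $A\subseteq X_2$ such that $|A|\le2$ and $B_{C,A}$ is planar. Apply Proposition 16 to $B_{C,A}$, with its vertices outside $C$ as terminals, and mark the retained edges. Every vertex is incident with a small number of marked edges.

Let $e=xv$ be unmarked, where $x\in X$ and $v\in C$. Let $S$ planarize $G-e$ with $|S|\le k$. If $x\in S$, then $S$ planarizes $G$. Otherwise apply the claim to $S\cup\{v\}$. The set $A=(N(C)\cap X_2)\setminus S$ contains $x$, and $B_{C,A}$ is one of the pieces just processed.

The graph $G-(S\cap X_2)$ is a host of this piece, so $e$ is irrelevant in it. It follows that $\mathrm{pl}(G)\le|S|$. Hence $e$ is irrelevant in $G$. We may therefore assume that all vertices of $X$ have small degree.

**Step 5: conclusion.** The piece $(G-X,N(X))$ now has a small number of terminals. Proposition 16 either gives an irrelevant edge or shows that $G-X$ has small cycle rank. In the latter case $G$ has small cycle rank too.

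The algorithm repeats the following operations for as long as possible:

- delete a vertex of degree at most one;
- suppress a vertex of degree two, discarding any parallel edge, and replace the vertex in $X$ by a neighbour if necessary;
- delete an irrelevant edge found by Steps 1–5.

Each operation takes polynomial time, shrinks the graph, preserves $\mathrm{pl}_k$, and produces a topological minor. The final graph is empty, or it has minimum degree at least three and small cycle rank. In the latter case its order $n$ is at most twice its cycle rank, so $n\le((k+|X|+2)\log n)^{O(1)}$. This gives $n\le(k+|X|+2)^{O(1)}$. ∎

## 7. Remarks

The exponent is a large absolute constant, which we have not tried to optimize. Lemma 14 uses a fixed finite table, independent of $k$, whose existence follows from well-quasi-ordering.

We do not settle deletion to arbitrary minor-closed classes. Lemma 4 does not depend on the target class, but Lemmas 6, 8 and 15 and the decomposition in Section 6 use that the target is planarity.

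## References

1. J. A. Bondy and U. S. R. Murty. *Graph Theory.* Springer, 2008, Chapter 10.
2. B. Mohar and C. Thomassen. *Graphs on Surfaces.* Johns Hopkins University Press, 2001. (Background on plane topology.)
3. C. Busch, R. LaFortune and S. Tirthapura. Sparse covers for planar graphs and graphs that exclude a fixed minor. *Algorithmica* 69, 2014.
4. M. Cygan et al. *Parameterized Algorithms.* Springer, 2015.
5. F. V. Fomin, D. Lokshtanov, N. Misra and S. Saurabh. Planar $\mathcal F$-deletion: approximation, kernelization and optimal FPT algorithms. FOCS 2012.
6. F. V. Fomin, D. Lokshtanov, S. Saurabh and M. Zehavi. *Kernelization.* Cambridge University Press, 2019.
7. A. Ghazy, J. Greilhuber and T. A. Hartmann. Exploring minimal blocking sets for kernelization lower bounds for $\mathcal F$-minor deletion. arXiv:2610.18719, 2026.
8. B. M. P. Jansen, D. Lokshtanov and S. Saurabh. A near-optimal planarization algorithm. SODA 2014.
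9. B. M. P. Jansen, M. Pilipczuk and E. J. van Leeuwen. A deterministic polynomial kernel for odd cycle transversal and vertex multiway cut in planar graphs. STACS 2019.
10. B. M. P. Jansen and M. Włodarczyk. Lossy planarization: a constant-factor approximate kernelization for planar vertex deletion. STOC 2022; arXiv:2202.02174.
11. D. Marx and I. Schlotter. Obtaining a planar graph by vertex deletion. *Algorithmica* 62, 2012.
12. L. Morelle, I. Sau, G. Stamoulis and D. M. Thilikos. Faster parameterized algorithms for modification problems to minor-closed classes. *TheoretiCS* 3, Article 19, 2024.
13. M. Naor, L. J. Schulman and A. Srinivasan. Splitters and near-optimal derandomization. FOCS 1995.
14. M. Pilipczuk, M. Pilipczuk, P. Sankowski and E. J. van Leeuwen. Network sparsification for Steiner problems on planar and bounded-genus graphs. *ACM Trans. Algorithms* 14, 2018.
15. N. Robertson and P. D. Seymour. Graph minors XIII, XX and XXIII. *J. Combin. Theory Ser. B* 63 (1995), 92 (2004) and 100 (2010).
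16. I. Sau, G. Stamoulis and D. M. Thilikos. $k$-apices of minor-closed graph classes. I. Bounding the obstructions. *J. Combin. Theory Ser. B* 161, 2023.
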